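\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{introA}{Theorem~\ref{Thm:Manifold}}
\newtheorem*{introB}{Theorem~\ref{Thm:Complex}}
\newtheorem*{introC}{Corollary~\ref{Cor:Dimensions}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Link}{\mathsf{L}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\st}{\operatorname{st}}

\begin{document}

\title[Atoroidal four-manifolds]{From Penrose planes to atoroidal, non-hyperbolic four-manifolds}
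\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $M$ is a closed aspherical manifold whose fundamental group has no Baumslag--Solitar subgroup.
In dimension at most three, $\pi_1(M)$ must be Gromov hyperbolic.
We prove that this fails in dimension four.
We also obtain a finite aspherical three-complex whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroup.

The examples come from branched covers of the four-torus.
We study their groups by collapsing the leaves of an invariant foliation, with each cusp collapsed together with all of the leaves that meet it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For non-zero integers $m$ and $n$, the \emph{Baumslag--Solitar group} is $\BS(m,n) = \langle a, t \mid t a^m t^{-1} = a^n \rangle$.
No hyperbolic group contains one.
Gromov asks whether, for the fundamental group of a finite aspherical complex, this is the only obstruction to hyperbolicity; see~\cite[Question~1.1]{Bestvina}.
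The model for his question is the hyperbolisation theorem of Thurston and Perelman: a closed aspherical three-manifold is hyperbolic unless its group contains $\ZZ^2 = \BS(1,1)$.

Italiano, Martelli, and Migliorini~\cite{IMM} give a negative answer.
They find a cusped hyperbolic five-manifold that fibres over the circle, pass to a finite cover, and cone off the boundary three-tori of a fibre.
Martelli~\cite{Martelli} shows that the monodromy of one such fibration is affine for a flat cone metric.
From this he obtains a locally CAT(0) space whose group is not hyperbolic and does not contain $\ZZ^2$.

These spaces have dimension four.
They are not manifolds, and deleting the cone points brings back copies of $\ZZ^3$.
Reflection and hyperbolisation techniques, as in~\cite{AOS}, turn complexes into closed manifolds, but they raise the dimension.
To our knowledge, the question has remained open
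\begin{enumerate}
\item for closed aspherical four-manifolds, where it is the direct analogue of hyperbolisation, and
\item for complexes of dimension less than four.
\end{enumerate}
Kent and Leininger~\cite{KL} build closed aspherical atoroidal surface bundles over surfaces.
They note that each either has hyperbolic fundamental group or is a counterexample in the first case.
They expect the former.

\subsection{Our results}

We give counterexamples in both cases.

\begin{introA}
There is a closed, orientable, smooth, aspherical four-manifold whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{introA}

\begin{introB}
There is a finite aspherical three-complex whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{introB}

Together with relative hyperbolisation, this settles the question for closed manifolds in every dimension.

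\begin{introC}
There is a closed aspherical $n$--manifold, with fundamental group not hyperbolic and having no Baumslag--Solitar subgroup, if and only if $n \geq 4$.
\end{introC}

The construction is short.
The four-torus that parametrises Penrose tilings~\cite{deBruijn} contains five two-tori that meet only at the origin.
We delete a ball about the origin and take a cover $W$, branched to high order along the five tori.
The components of $\partial W$ are hyperbolic three-manifolds.
The three-complex is a spine of $W$, and the four-manifold is the double of $W$.

Our method for analysing $\pi_1(W)$ resembles a construction of Manning, Schleimer, and Segerman~\cite{MSS}.
Their \emph{link space} is a bifoliated plane with cusps.
They crush each non-cusp leaf to a point, and they crush each cusp, with all of its leaves, to a single point.
The coarse geometry of the group is then read from its action on the quotient.
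Degenerations are controlled by the absence of infinite foliated strips.

We also collapse leaves, in a four-dimensional link space, and we adopt their terminology.
Their last step is Yaman's characterisation of relative hyperbolicity.
That cannot be ours, since $\pi_1(W)$ is not hyperbolic relative to its cusps.
Instead we collapse leaves over one convex box at a time, and we prove that the quotient is a CAT(0) two-complex.
A copy of $\ZZ^2$ gives a flat in this complex.
The flat contains an infinite strip, which the irrationality of the golden ratio forbids.

Several ideas are borrowed.
The arrangement of tori, and branching along it, underlie Martelli's example; there the cusps have flat cross-sections.
Branched covers are used to create negative curvature in~\cite{GT, Brady}.
Our two-complexes resemble the Deligne complexes of Charney and Davis~\cite{CD}, with Proposition~\ref{Prop:Tight} playing the role of a lemma of Appel and Schupp~\cite{AS}.
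Proposition~\ref{Prop:Strip} is related to an observation in~\cite{KL}: a loop on the punctured torus fills with its image under the figure-eight monodromy.
Our proofs use no hyperbolic five-manifolds and no computer calculations.

\subsection{Outline}

In Section~\ref{Sec:Planes} we define the arrangement and the link space.
In Section~\ref{Sec:Model} we classify short circuits in the space of leaves around a cusp.
In Section~\ref{Sec:Collapse} we collapse leaves, prove that the quotient is CAT(0), and deduce that the link space is contractible.
In Section~\ref{Sec:Strips} we restrict the elements that preserve two cusps or two parallel planes.
In Section~\ref{Sec:BS} we rule out Baumslag--Solitar subgroups.
We assemble the examples in Section~\ref{Sec:Proofs}.
Appendix~\ref{App:Tools} states the standard results that we quote.

\section{Penrose planes}
\label{Sec:Planes}

\subsection{The arrangement}

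Let $V = \CC \times \CC$, regarded as a ring under coordinatewise operations.
Define $p \colon V \to \CC$ by $p(z,w) = z$.
Set
\[
\zeta = e^{2\pi i/5}, \qquad \xi = (\zeta, \zeta^2), \qquad \tau = \xi + \xi^{-1}.
\]
Then $\Lambda = \ZZ[\xi]$ is a lattice in $V$, and $p$ is injective on $\Lambda$.
The subring $\calO = \ZZ[\tau]$ is a lattice in $\RR^2 \subset V$.
We have $\tau^2 + \tau = 1$, so $\tau$ is an irrational unit.
Also $\Lambda = \calO \oplus \calO\xi$.

\begin{definition}
For $j \in \ZZ/5$ set $\Pi_j = \xi^j \RR^2 = \RR\zeta^j \times \RR\zeta^{2j}$.
A \emph{plane of type $j$} is a translate of $\Pi_j$ by an element of $\Lambda$.
\end{definition}

Multiplication by $\xi$ permutes the five types cyclically.
Write points of $V$ as $y + x\xi$, with $x, y \in \RR^2$.
Define linear maps $\ell_j \colon V \to \RR^2$ by $\ell_0 = x$ and
\begin{equation}
\label{Eqn:Forms}
\ell_j = y - u_j x, \qquad (u_1, u_2, u_3, u_4) = (0, -\tau^{-1}, 1, -\tau).
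\end{equation}
We have $\xi^2 = \tau\xi - 1$, $\xi^3 = -\tau(1 + \xi)$, and $\xi^4 = \tau - \xi$.
Thus the kernel of $\ell_j$ is $\Pi_j$.

\begin{lemma}
\label{Lem:Planes}
\leavevmode
\begin{enumerate}
\item The planes of type $j$ are the fibres of $\ell_j$ over the points of $\calO$.
\item Planes of different types meet in exactly one point, and this point lies in $\Lambda$.
\item The image under $p$ of a plane of type $j$ is a line parallel to $\zeta^j$. This line determines the plane.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement holds because $\ell_j(\Lambda) = \calO$.
Up to sign, the differences $u_i - u_j$ are $1$, $\tau$, $\tau^{-1}$, and $\tau^{-2}$.
These are units.
So, for $i \neq j$, the map $(\ell_i, \ell_j)$ is an isomorphism taking $\Lambda$ onto $\calO^2$.
This gives the second statement.
Finally, if $\Pi$ has type $j$ then the line $p(\Pi)$ determines $j$ and the first coordinate of $\ell_j(\Pi)$.
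An element of $\calO$ is determined by its first coordinate.
\end{proof}

\subsection{The link space}

Fix a prime $k$, large enough for the results of Section~\ref{Sec:Model}.
All of our orbifolds have cone angle $2\pi/k$ along a submanifold of codimension two.
The universal cover of such an orbifold is the branched cover determined by the normal closure of the $k$th powers of the meridians.

Suppose that an affine map between two of these orbifolds sends non-singular points to non-singular points.
Suppose that it sends each meridian to a meridian or to a trivial loop.
Then it induces a homomorphism of orbifold fundamental groups, and it lifts to an equivariant map of universal covers.
We use this repeatedly.

\begin{definition}
Let $V_k$ be the orbifold with underlying space $V - \Lambda$ that is singular along all of the planes.
The \emph{link space} $\Link$ is its universal cover.
Let $K$ be the orbifold fundamental group of $V_k/\Lambda$.
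Each $g \in K$ acts on $\Link$, covering the translation of $V$ by some $\bar g \in \Lambda$.

A \emph{lifted plane} is a component of the preimage of $\Pi - \Lambda$, where $\Pi$ is a plane.
Fix a small radius so that the closed balls of that radius about the points of $\Lambda$ are disjoint, and each meets only the planes through its centre.
A \emph{cusp} is a component of the preimage of one of the punctured open balls.
\end{definition}

Let $P_k$ be the orbifold $\RR^2$, with cone points at $\calO$.
Let $F$ be the orbifold fundamental group of $P_k/\calO$.
This is a cocompact fuchsian group.
Again each $f \in F$ covers a translation $\bar f \in \calO$.
A choice of lift of $\ell_j \colon V_k \to P_k$ gives a homomorphism
\[
\phi_j \colon K \to F \qquad \text{with} \qquad \overline{\phi_j(g)} = \ell_j(\bar g).
\]

\begin{lemma}
\label{Lem:Good}
The link space is a manifold.
The pointwise stabiliser of a lifted plane is a group of rotations of order $k$.
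Some subgroup of finite index in $K$ acts freely on $\Link$.
\end{lemma}

\begin{proof}
The homomorphism $\phi_j$ is injective on the local groups along planes of type $j$.
This gives the first two statements.
For the third, choose a torsion-free normal subgroup $F'$ of finite index in $F$, and intersect the five groups $\phi_j^{-1}(F')$.
\end{proof}

\section{The model cusp}
\label{Sec:Model}

Let $C_k$ be the orbifold with underlying space $V - \{0\}$ that is singular along $\Pi_0, \ldots, \Pi_4$ only.
Let $Q_k$ be its unit sphere, so that $C_k \cong Q_k \times \RR$.
The singular set of $Q_k$ is a link of five great circles.
Let $X$ be the complement of this link.

Multiplication by $\xi$ and complex conjugation generate a dihedral group of order ten, acting freely on $X$.
The quotient of $S^3$ by $\xi$ is the lens space $L(5,2)$.
Conjugation presents this as the double branched cover of the figure-eight knot.
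Thus $X$ covers the figure-eight knot complement, and so $X$ is hyperbolic; see~\cite{Walsh}.
By Theorem~\ref{Thm:Filling}, for large $k$ the orbifold $Q_k$ is hyperbolic as well.

\begin{definition}
\label{Def:Forget}
Suppose that $v \in \Lambda$.
The \emph{forgetful map at $v$} is the map $V_k \to C_k$ given by subtracting $v$.
It forgets all planes that miss $v$.
\end{definition}

This map restricts to an isomorphism from a small sphere about $v$ to a copy of $Q_k$.
So $\pi_1(Q_k)$ injects into the fundamental group of any suborbifold of $V_k$ containing that sphere.
In particular, every cusp is a copy of $\HH^3 \times \RR$, with stabiliser isomorphic to $\pi_1(Q_k)$.

\subsection{Tight graphs}

Let $\widetilde Q_k$ be the universal cover of $Q_k$.
We also allow $k = \infty$; here $\widetilde Q_\infty$ is the completion of the universal cover of $X$ in the spherical metric.
An \emph{axis} is a component of the preimage of the link.

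The circle $S = \{(z,0) : |z| = 1\}$ meets each component of the link twice.
These ten points cut $S$ into arcs of length $\pi/5$.
Let $\calG_k \subset \widetilde Q_k$ be the preimage of $S$.
This is a metric graph.
Each vertex has valence $2k$, and has the \emph{type} of the plane below it.

\begin{definition}
\label{Def:Tight}
Suppose that $\calG$ is a metric graph, with a map to the unit circle that is locally isometric on each edge.
Suppose that a group acts on $\calG$, preserving the map.
A \emph{circuit} is a locally injective loop in $\calG$.
A \emph{fold} of a circuit is a point where its projection to the circle is not locally injective.
We call $\calG$ \emph{tight} if the following hold.
\begin{enumerate}
\item Every circuit has length at least $2\pi$.
\item Suppose that a circuit of length $2\pi$ has a fold $a$.
Then it has exactly one other fold $b$, and the two arcs $\alpha$ and $\beta$ from $a$ to $b$ have length $\pi$.
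Furthermore, any group element taking an initial segment of $\alpha$ to an initial segment of $\beta$ takes $\alpha$ to $\beta$.
\end{enumerate}
\end{definition}

Suppose that $\calG$ has a locally injective map to a tight graph, commuting with the maps to the circle and equivariant for some homomorphism of the groups.
Then $\calG$ is tight.
This is because circuits map to circuits, and because a locally injective path is determined by its starting point and its image.

\begin{proposition}
\label{Prop:Tight}
For all sufficiently large finite $k$, the graph $\calG_k$ is tight for the action of $\pi_1(Q_k)$.
\end{proposition}

We will show that a short circuit visits each of the five types twice.
This takes three lemmas.

\begin{lemma}
\label{Lem:EveryType}
Every circuit in $\calG_\infty$ visits a vertex of every type.
\end{lemma}

\begin{proof}
Suppose not.
By symmetry we may assume that there is an embedded cycle $\gamma$ lying over the open half-space $H = \{\operatorname{Im} z > 0\}$.
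Let $\Omega \cong X \times \RR$ be the complement in $V$ of the five planes $\Pi_j$.
By \eqref{Eqn:Forms}, the map $x \colon \Omega \to \RR^2 - \{0\}$ is a fibre bundle; the fibre over $x$ is $\RR^2$ minus the four points $u_j x$.
The base is aspherical, so the fibre is $\pi_1$--injective.
The set $H \cap \Omega$ is the preimage of an open half-plane, so it too is $\pi_1$--injective.
Thus its lifts to the universal cover of $\Omega$ are simply connected.

Push $\gamma$ off the axes, by winding about each axis from the incoming edge to the outgoing edge.
The result is a loop in one such lift, say $\widetilde H$.
Choose a point of $\gamma$ in the middle of an edge, lying over $(e^{i\theta}, 0)$.
The set $\{\arg z = \theta\}$ is convex and misses the planes.
Its lift through the chosen point is a connected, properly embedded hypersurface in $\widetilde H$.
It meets $\calG_\infty$ only at that point.
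So our loop crosses it exactly once.
This is impossible in a simply connected manifold.
\end{proof}

\begin{lemma}
\label{Lem:Lift}
For all sufficiently large $k$, every circuit in $\calG_k$ with at most ten edges is the image of a circuit in $\calG_\infty$.
\end{lemma}

\begin{proof}
Let $X_0$ be the complement of a thin tubular neighbourhood of the link.
Identify $\widetilde Q_k$ with $\HH^3$, as in Theorem~\ref{Thm:Filling}.
In this proof \emph{bounded} means bounded independently of $k$.

Each axis lies in a round tube.
The tubes are convex, and the distance between any two has a positive lower bound independent of $k$.
Thus the nearest point projection of one tube to another has bounded diameter.
Each edge of $\calG_k$ meets the complement of the tubes in an \emph{arc} of bounded length.

Suppose that $\gamma$ is the given circuit.
Form a finite graph $\Theta$ whose edges are those of $\gamma$ and whose vertices are the axes that they meet.
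Consider an embedded cycle in $\Theta$, and a tube $T$ that it visits.
The two arcs of the cycle at $T$ are joined by a chain of at most ten arcs and nine other tubes.
Project this chain to $T$.
We find that the two endpoints on $\partial T$ are a bounded distance apart in $\HH^3$.
Since the radius of $T$ is large, they are also joined by a path of bounded length in $\partial T$.

Now consider a block of $\Theta$: that is, a bridge, a loop, or a maximal two-connected subgraph.
Any two ends of edges of the block, at a common vertex, lie on an embedded cycle.
So we may join the arcs of the block by paths in the boundaries of tubes, one for each such pair of ends.
We obtain a connected graph, of bounded total length, mapping to the preimage of $X_0$.
Only finitely many conjugacy classes in $\pi_1(X)$ are represented by loops of bounded length in $X_0$.
For large $k$, none of the non-trivial ones dies in $\pi_1(Q_k)$.
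Thus the graph lifts to the universal cover of $X_0$.
In this lift, edges of the block that shared an axis still share an axis.

The blocks of $\Theta$ are arranged in a tree.
We lift them one at a time, using deck transformations of $\widetilde Q_\infty \to \widetilde Q_k$ to match the axes at the cut vertices.
Consecutive edges of $\gamma$ now lift to edges ending on a common axis of $\widetilde Q_\infty$.
That axis covers a geodesic line in $\HH^3$, so it maps injectively.
Hence the two lifted edges end at the same vertex.
This gives the desired circuit.
\end{proof}

\begin{lemma}
\label{Lem:Index}
Suppose that $k$ is finite.
For each type $j$ there is a function $n_j$ on the edges of $\calG_k$ with the following properties.
\begin{enumerate}
\item It is constant on the edges at any vertex of type other than $j$.
\item It is injective on the edges at any vertex of type $j$.
\item It is invariant under rotations about axes of type other than $j$.
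\end{enumerate}
\end{lemma}

\begin{proof}
Lift $\ell_j$ to a map from $\widetilde Q_k$ to the $k$--fold cover of $\RR^2$ branched at the origin.
The complement of the second coordinate axis lifts to $2k$ open half-planes.
The first coordinate of $\ell_j(z,0)$ vanishes only when $z \in \RR\zeta^j$.
So each open edge, and each vertex of type other than $j$, is sent into one of the half-planes.
Let $n_j$ record which one.
This gives the first property.
Near a vertex of type $j$, the lifted map is the projection to a disc normal to the axis.
This gives the second.
Meridians of the other types act trivially on the cover of $\RR^2$, which gives the third.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Tight}]
Suppose that $\gamma$ is a circuit with at most ten edges.
By Lemmas~\ref{Lem:EveryType} and~\ref{Lem:Lift} it visits every type.
It cannot visit type $j$ exactly once, as then $n_j$ would change exactly once around $\gamma$.
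So $\gamma$ has ten edges and visits each type exactly twice.
In particular its length is $2\pi$.

Suppose that $\gamma$ has a fold.
Then its projection to $S$ has degree zero, and lifts to a closed walk of ten steps in the line.
This walk covers an interval, crossing each edge of the interval at least twice.
All five types occur, so the interval has four or five edges.
If it has four, then each of its ends is visited twice.
The walk then has at least $4 + 2 + 2 + 4$ steps, which is too many.
Thus the walk runs once in each direction along five edges.

So there are two folds $a$ and $b$, of type zero say, and two arcs $\alpha$ and $\beta$ of length $\pi$.
Fix $j \neq 0$.
Each arc has exactly one vertex of type $j$.
The function $n_j$ agrees on the first edges of the two arcs, and also on their last edges.
Hence it agrees on all corresponding edges.

Suppose that $r \in \pi_1(Q_k)$ takes the first edge of $\alpha$ to that of $\beta$.
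Then $r$ is a rotation about the axis through $a$.
So, for all $j \neq 0$, the function $n_j$ agrees on corresponding edges of $r(\alpha)$ and $\beta$.
Applying Lemma~\ref{Lem:Index}(2) at each interior vertex in turn, we find that $r(\alpha) = \beta$.
\end{proof}

\section{Collapsing leaves}
\label{Sec:Collapse}

The fibres of $p$ foliate $V$.
The projections of the planes are dense in $\CC$.
To obtain a simplicial quotient, we therefore collapse leaves over one box at a time.

\subsection{Boxes}

\begin{definition}
Suppose that $d \in \Lambda$; we allow $d = 0$.
A \emph{box with period $d$} is a set $B = B_0 + \RR d$, where $B_0 \subset V$ is a compact convex polytope with non-empty interior.
We require that $\partial B$ miss $\Lambda$, and that every plane meeting $B$ meet its interior.
\end{definition}

All but countably many dilates of $B_0$, about an interior point, satisfy the last two conditions.
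So $V$ is an ascending union of boxes with period $d$.

Fix a box $B$.
Let $\widetilde B$ be the universal cover of the suborbifold $B - \Lambda$ of $V_k$.
It covers a component of the preimage of $B$ in $\Link$.
Let $G_B$ be the orbifold fundamental group of $(B - \Lambda)/\ZZ d$.
The map $\widetilde B \to \Link$ is equivariant for the natural homomorphism $G_B \to K$.
Form $\widehat B$ from $\widetilde B$ by adding a \emph{cusp point} at the centre of each cusp.
Each cusp point has a neighbourhood that is a cone on $\HH^3$.
So the inclusion $\widetilde B \subset \widehat B$ is a homotopy equivalence.

Set $D = p(B)$.
This is a polygon or a strip.
Since $p$ is injective on $\Lambda$, the map $B \to D$ is proper.
Choose linear, $\ZZ d$--invariant triangulations of $B$ and $D$ that make this map simplicial.
We arrange that the union of the planes, and the set of lattice points, meet $B$ in full subcomplexes.
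The triangulation of $B$ lifts to $\widehat B$.

\subsection{Decomposition elements}

\begin{definition}
A \emph{decomposition element} is a component of a fibre of the map $\widehat B \to D$.
The \emph{leaf complex} $Y = Y_B$ is the quotient of $\widehat B$ by the decomposition elements.
\end{definition}

Over the interior of a simplex, a simplicial map is a product.
So $Y$ has one simplex for each component of the preimage of each open simplex of $D$.
We give these simplices their euclidean metrics from $D$.
There are finitely many shapes.
The group $G_B$ acts on $Y$ by isometries, covering translations of $D$.
Since $\widehat B$ is simply connected and the decomposition elements are connected, $Y$ is simply connected.

For $z \in D$, the fibre $B_z = B \cap p^{-1}(z)$ is convex.
We call its non-empty intersections with planes \emph{chords}.
By Lemma~\ref{Lem:Planes}, there are four kinds of decomposition element.
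\begin{enumerate}
\item If $B_z$ has no chord, then the element is a copy of $B_z$.
This holds over the interior of every triangle.
\item If $B_z$ has exactly one chord, then the element is a \emph{book}.
It consists of one lift of the chord, with $k$ copies of each complementary piece attached.
\item If $B_z$ has several chords and misses $\Lambda$, then the chords are disjoint.
The element is a union of convex pieces and lifted chords.
It is homotopy equivalent to their incidence graph.
\item If $B_z$ contains a point of $\Lambda$, then the element is a cone on a single cusp point.
It contains all of the leaves that emanate from that cusp.
\end{enumerate}
The last kind is our version of the \emph{clamshells} of~\cite{MSS}.
The last two kinds occur only over vertices.

We call an edge of $Y$ \emph{singular} if the elements over its interior are books.
The set of points of $B$ over an open triangle is convex and misses the planes.
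So the closure of any of its lifts maps homeomorphically to its closure.
It follows that the triangles at a singular edge correspond to the $2k$ sectors about the lifted plane.
The rotations about that plane act simply transitively on the $k$ triangles lying over each side.
At a non-singular edge there is at most one triangle over each side.

\subsection{Non-positive curvature}

An element of $G_B$ that fixes a point of $Y$ covers the identity on $D$, and hence on $B$.
The link of a vertex of $Y$ maps to the circle of directions in $\CC$.
The stabiliser of the vertex preserves this map.

\begin{lemma}
\label{Lem:Links}
The link of every vertex $y$ of $Y$ is tight.
\end{lemma}

\begin{proof}
Let $z \in D$ be the image of $y$.
Suppose first that $z = p(v)$ for some $v \in \Lambda$, not necessarily in $B$.
By Lemma~\ref{Lem:Planes}(3), every plane whose projection contains $z$ passes through $v$.
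Lift the forgetful map at $v$ to a map from $\widetilde B$ to the universal cover of $C_k$.

In that cover, consider the components of the fibres of $p$ over the unit circle.
Each is a copy of $\CC$ or a book, and contains exactly one point of $\calG_k$.
After rescaling, the same holds over any circle about the origin.
The link of $y$ consists of decomposition elements over a small circle about $z$.
Each is sent into one of these components.
So we obtain an equivariant map from the link of $y$ to $\calG_k$, commuting with the maps to the circle.

This map is locally injective along the edges of the link.
A vertex of the link corresponds to an edge $e$ of $Y$.
If $e$ is not singular, then its triangles lie over different sides, and so have different images.
If $e$ is singular, then its plane passes through $v$ and is not forgotten.
So the $2k$ sectors about it are sent to distinct sectors.
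Thus the map is locally injective, and we apply Proposition~\ref{Prop:Tight}.

Suppose instead that $z$ is not in $p(\Lambda)$.
By Lemma~\ref{Lem:Planes}, at most one plane has $z$ in its projection.
Forget all of the others and repeat the argument.
The target graph is now either the circle, or two vertices joined by $2k$ edges of length $\pi$.
Both are tight.
\end{proof}

\begin{corollary}
\label{Cor:CAT0}
The leaf complex $Y$ is a CAT(0) simplicial complex.
\end{corollary}

\begin{proof}
Lemma~\ref{Lem:Links} and Theorem~\ref{Thm:CAT0}(1) show that $Y$ is CAT(0).
The map $Y \to D$ does not increase distances and is isometric on simplices.
So simplices are convex, and are determined by their vertices.
\end{proof}

\subsection{Contractibility}

\begin{lemma}
\label{Lem:Elements}
Every decomposition element is contractible.
\end{lemma}

\begin{proof}
Only elements of the third kind need an argument.
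Suppose that $L$ is one of these, lying over the vertex $y$.
It is enough to show that $L$ is simply connected.
Let $U \subset \widehat B$ be the preimage of the open star $\st(y)$.
By Theorem~\ref{Thm:Simplicial}, the set $U$ is homotopy equivalent to $L$.
The set $\st(y) - \{y\}$ contains no vertices, so all elements over it are contractible.
Hence $U - L \to \st(y) - \{y\}$ is a homotopy equivalence.

Geodesics to $y$ give a map from $Y - \{y\}$ to the link of $y$.
Composing, we obtain a map from $\widehat B - L$ to the link, whose restriction to $U - L$ is a homotopy equivalence.
Thus every covering space of $U - L$ extends over $\widehat B - L$.
It follows that the universal cover of $U$ extends to a covering space of $\widehat B$.
Since $\widehat B$ is simply connected, that covering is trivial.
So $U$ is simply connected.
\end{proof}

\begin{proposition}
\label{Prop:Contractible}
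The link space $\Link$ is contractible.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Elements} and Theorem~\ref{Thm:Simplicial}, the map $\widehat B \to Y$ is a homotopy equivalence.
So $\widetilde B$ is contractible, by Corollary~\ref{Cor:CAT0}.
Now $\Link$ is simply connected.
Any map of a sphere of dimension at least two to $\Link$ projects into some box $B$.
It then lifts to $\widetilde B$, and so is null-homotopic.
\end{proof}

\section{Cusps and strips}
\label{Sec:Strips}

We now turn to the action of the group on the leaf complexes.

\subsection{Stabilisers}

\begin{lemma}
\label{Lem:Stabilisers}
Suppose that $B$ is a box.
\begin{enumerate}
\item The stabiliser in $G_B$ of a singular edge is its group of rotations.
All other edges, and all triangles, have trivial stabiliser.
\item An element of infinite order fixes at most one point of $Y$.
\item No point stabiliser contains a Baumslag--Solitar group.
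\end{enumerate}
\end{lemma}

\begin{proof}
Point stabilisers consist of deck transformations of $\widetilde B \to B - \Lambda$.
A deck transformation preserving a lift of a convex piece is trivial.
One preserving a lifted chord is a rotation.
This gives (1).
An element fixing two points fixes the geodesic between them, so (1) implies (2).

Consider a decomposition element of the third kind.
By Lemma~\ref{Lem:Elements} its incidence graph is a tree.
Its stabiliser acts on this tree with finite vertex stabilisers.
So the torsion-free subgroups of the stabiliser are free.
Baumslag--Solitar groups are torsion-free and are not free.
Finally, the stabiliser of an element of the fourth kind is the hyperbolic group $\pi_1(Q_k)$.
This gives (3).
\end{proof}

\begin{proposition}
\label{Prop:TwoCusps}
Suppose that $g \in K$ preserves each of two distinct cusps $N$ and $N'$ of $\Link$.
Then $g$ has finite order.
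\end{proposition}

\begin{proof}
Choose a path $\gamma$ from $N$ to $N'$.
Join the ends of $\gamma$ to those of $g(\gamma)$ by paths in $N$ and in $N'$.
The resulting loop bounds a singular disc in $\Link$.
Choose a compact box $B$ containing the projections of this disc, of $N$, and of $N'$.
Lift the disc to $\widetilde B$.
Let $\tilde g \in G_B$ be the lift of $g$ that takes the side over $\gamma$ to the side over $g(\gamma)$.
Then $\tilde g$ fixes two distinct cusp points, and hence two vertices of $Y$.
By Lemma~\ref{Lem:Stabilisers}(2) it has finite order.
\end{proof}

\subsection{Parallel planes}

\begin{lemma}
\label{Lem:Normaliser}
Suppose that $g \in K$ normalises the group of rotations about a lifted plane.
Then $g$ preserves that lifted plane.
\end{lemma}

\begin{proof}
The fixed set of the rotation group is a locally finite, disjoint union of lifted planes.
Since $k$ is prime, Proposition~\ref{Prop:Contractible} and Theorem~\ref{Thm:Smith} imply that the fixed set is connected.
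\end{proof}

The next result says that there are no periodic strips between parallel planes.

\begin{proposition}
\label{Prop:Strip}
Suppose that $g \in K$ preserves a lift of each of two distinct planes of the same type.
Then $\bar g = 0$.
\end{proposition}

\begin{proof}
By symmetry we may assume that the first plane is $\Pi_0$.
Let $\widetilde\Pi$ be its given lift.
The second lift is $h(\widetilde\Pi)$, for some $h \in K$.
Set $c = \ell_0(\bar h)$.
As the planes are distinct, $c \neq 0$.
Both $g$ and $g' = h^{-1} g h$ preserve $\widetilde\Pi$.

By \eqref{Eqn:Forms}, the maps $\ell_1, \ldots, \ell_4$ all restrict to the identity on $\Pi_0 = \RR^2$.
They send $\Pi_0 - \Lambda$ into the non-singular part of $P_k$.
So we may choose their lifts to agree on $\widetilde\Pi$.
The homomorphisms $\phi_1, \ldots, \phi_4$ then agree on the stabiliser of $\widetilde\Pi$.
Call the common restriction $\phi$.
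For each $j \neq 0$ we have
\[
\phi_j(h) \, \phi(g') \, \phi_j(h)^{-1} = \phi(g).
\]
Thus $f_j = \phi_1(h) \phi_j(h)^{-1}$ commutes with $\phi(g)$.
Its translation is
\[
\bar f_j = \ell_1(\bar h) - \ell_j(\bar h) = u_j c.
\]

Suppose that $\bar g \neq 0$.
Since $\bar g$ lies in $\Pi_0$, the element $\phi(g)$ has non-zero translation, and so has infinite order.
Its centraliser in the fuchsian group $F$ is then cyclic.
However, $\bar f_3 = c$ and $\bar f_4 = -\tau c$ are linearly independent over $\QQ$.
This is a contradiction.
\end{proof}

\section{No Baumslag--Solitar subgroups}
\label{Sec:BS}

Here is the main step in the proofs of our theorems.

\begin{proposition}
\label{Prop:NoBS}
The group $K$ has no Baumslag--Solitar subgroup.
\end{proposition}

We first move the problem into a box.

\begin{lemma}
\label{Lem:IntoBox}
Suppose that $A < K$ is a Baumslag--Solitar group.
Then, for some box $B$, the inclusion of $A$ factors through $G_B \to K$.
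\end{lemma}

\begin{proof}
Let $a$ and $t$ be the standard generators of $A$.
Let $\bar A < \Lambda$ be its group of translations.
We claim that $\bar A$ is cyclic.

Fix $j$.
If $\phi_j(a)$ has finite order, then $\ell_j(\bar a) = 0$.
If not, then $\phi_j(t)$ preserves the axis of $\phi_j(a)$ in $\HH^2$, and so $\phi_j(A)$ is virtually cyclic.
In either case $\ell_j(\bar A)$ has rank at most one.

Suppose that $\bar A$ has rank two.
Then it meets every $\Pi_j$ non-trivially.
Taking $j = 0$ and $j = 1$, we find that $\bar A \otimes \QQ$ is spanned by $y$ and $x\xi$, for some non-zero $x, y \in \calO$.
Taking $j = 3$ shows that $y/x$ is rational.
Taking $j = 4$ shows that $y/x$ is a rational multiple of $\tau$.
This contradiction proves the claim.

So $\bar A = \ZZ d$ for some $d \in \Lambda$.
Thus $A$ lies in the orbifold fundamental group of $V_k/\ZZ d$.
This is the direct limit of the groups $G_B$, over an exhaustion by boxes with period $d$.
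As $A$ is finitely presented, its inclusion factors through one of them.
\end{proof}

\begin{lemma}
\label{Lem:NoFlats}
Suppose that $B$ is a box.
Then no subgroup of $G_B$ preserves a flat in $Y_B$ and acts on it as a lattice of translations.
\end{lemma}

Here a \emph{flat} is an isometrically embedded euclidean plane.

\begin{proof}
Suppose that $E$ is such a flat and that $A$ is such a subgroup.
By invariance of domain, $E$ contains every triangle whose interior it meets.
So $E$ is a subcomplex.
Call an edge of $E$ \emph{folded} if its two triangles in $E$ lie over the same triangle of $D$.
Folded edges are singular.

The link of a vertex of $E$ is a circuit of length $2\pi$.
By Lemma~\ref{Lem:Links}, the vertex meets either no folded edges, or exactly two, making an angle of $\pi$.
So the folded edges form a family of disjoint straight lines in $E$.
Away from these lines the map $E \to D$ is a local isometry.
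The family is non-empty, since $D$ contains no copy of the euclidean plane.
It is also locally finite and $A$--invariant.

Choose consecutive lines $\lambda$ and $\lambda'$ of the family.
The strip between them maps isometrically to a strip in $\CC$.
The torus $E/A$ has finitely many edges, so some $g \in A$ translates non-trivially along both lines.
Thus $\bar g \neq 0$.

\begin{claim}
All edges of $\lambda$ have the same stabiliser in $G_B$.
\end{claim}

\begin{proof}
Suppose that $e$ and $e'$ are consecutive edges of $\lambda$.
In the link of their common vertex they give the two folds of a circuit.
A non-trivial rotation $r$ about $e$ takes one triangle of $E$ at $e$ to the other.
By tightness, $r$ takes one half of the circuit to the other half.
So $r$ fixes $e'$.
Both stabilisers have prime order, so they are equal.
\end{proof}

Therefore $g$ normalises the rotation group of $\lambda$.
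Likewise it normalises that of $\lambda'$.
These two groups map isomorphically to the rotation groups of two lifted planes in $\Link$.
By Lemma~\ref{Lem:Normaliser}, the image of $g$ in $K$ preserves both lifted planes.
The planes below them project to the two sides of a strip in $\CC$.
So they are distinct and of the same type.
This contradicts Proposition~\ref{Prop:Strip}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:NoBS}]
By Lemma~\ref{Lem:IntoBox}, it suffices to rule out a subgroup $A \cong \BS(m,n)$ of $G_B$.
By Theorem~\ref{Thm:CAT0}(2), every element of $G_B$ either fixes a point of $Y$ or has positive translation length.

Suppose that $a$ fixes a point.
By Lemma~\ref{Lem:Stabilisers}(2), this is the only fixed point of $a^m$ and of $a^n$.
So $t$ also fixes it, contrary to Lemma~\ref{Lem:Stabilisers}(3).

Thus $a$ has positive translation length.
Since $a^m$ and $a^n$ are conjugate, $|m| = |n|$.
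So $a^m$ and $t^2$ generate a subgroup $A' \cong \ZZ^2$.
If a non-trivial element of $A'$ fixes a point then, as before, all of $A'$ fixes it.
This again contradicts Lemma~\ref{Lem:Stabilisers}(3).
So $A'$ acts freely.
Theorem~\ref{Thm:CAT0}(3) now gives a flat on which $A'$ acts as a lattice, contrary to Lemma~\ref{Lem:NoFlats}.
\end{proof}

\section{Building the examples}
\label{Sec:Proofs}

Let $\widetilde W$ be the complement of the cusps in $\Link$.
This is a deformation retract of $\Link$.
Using Lemma~\ref{Lem:Good}, choose a subgroup $K'$, of finite index in $K$, that acts freely.
Set $W = \widetilde W / K'$.
This is a compact, orientable, smooth four-manifold.
It is aspherical by Proposition~\ref{Prop:Contractible}.
The components of $\partial\widetilde W$ are copies of $\HH^3$.
So the components of $\partial W$ are aspherical and $\pi_1$--injective.

\begin{lemma}
\label{Lem:NotHyperbolic}
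The euclidean plane embeds quasi-isometrically in $\pi_1(W)$.
Thus $\pi_1(W)$ is not hyperbolic.
\end{lemma}

\begin{proof}
Give $\widetilde W$ the path metric pulled back from $V$.
Choose $z \in \CC$ outside the projections of the planes.
Then $\{z\} \times \CC$ misses every plane, and so lifts to $\Link$.
Let $Z$ be the part of this lift lying in $\widetilde W$.
It is a euclidean plane, minus a disjoint union of round discs of bounded radius.
Its path metric is within a factor of $\pi/2$ of the euclidean metric.
The second coordinate of $V$ gives a one-lipschitz map $\widetilde W \to \CC$, restricting to the natural inclusion on $Z$.
So $Z$ is quasi-isometrically embedded.
\end{proof}

\begin{theorem}
\label{Thm:Complex}
There is a finite aspherical three-complex whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{theorem}

\begin{proof}
Since $\partial W$ is non-empty, $W$ collapses to a three-dimensional spine.
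Apply Lemma~\ref{Lem:NotHyperbolic} and Proposition~\ref{Prop:NoBS}.
\end{proof}

\subsection{Doubling}

\begin{lemma}
\label{Lem:Double}
Suppose that $R$ is a compact, connected, aspherical manifold with non-empty boundary.
Suppose that
\begin{itemize}
\item the components of $\partial R$ are aspherical and $\pi_1$--injective,
\item the stabilisers of distinct boundary components of the universal cover intersect trivially, and
\item $\pi_1(R)$ is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{itemize}
Then the double $M$ of $R$ is aspherical.
Also, $\pi_1(M)$ is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{lemma}

\begin{proof}
By the first hypothesis, $M$ is a graph of aspherical spaces with $\pi_1$--injective edge maps.
So $M$ is aspherical.
The subgroup $\pi_1(R)$ is a retract of $\pi_1(M)$, and so is undistorted.
Thus $\pi_1(M)$ is not hyperbolic.

Consider the action on the Bass--Serre tree.
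By the second hypothesis, only the identity fixes a path of length two.
Suppose that $A = \langle a, t \rangle$ is a Baumslag--Solitar subgroup.
If $a$ has an axis, then $A$ preserves it and acts faithfully on it.
This is impossible, as $A$ is not virtually cyclic.
So $a$ fixes a vertex.
The fixed sets of the non-trivial powers of $a$ form a directed family of subtrees, each with at most one edge.
Their union is a vertex or an edge, and is preserved by $t$.
There are no inversions, so $A$ fixes a vertex.
This contradicts the third hypothesis.
\end{proof}

\begin{theorem}
\label{Thm:Manifold}
There is a closed, orientable, smooth, aspherical four-manifold whose fundamental group is not hyperbolic and has no Baumslag--Solitar subgroup.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{Lem:Double} to $W$.
We verified the first hypothesis above.
Since $W$ is aspherical, $\pi_1(W)$ is torsion-free; so Proposition~\ref{Prop:TwoCusps} gives the second.
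Lemma~\ref{Lem:NotHyperbolic} and Proposition~\ref{Prop:NoBS} give the third.
\end{proof}

\begin{corollary}
\label{Cor:Dimensions}
There is a closed aspherical $n$--manifold, with fundamental group not hyperbolic and having no Baumslag--Solitar subgroup, if and only if $n \geq 4$.
\end{corollary}

\begin{proof}
There are none for $n \leq 3$, by the classification of surfaces and by geometrisation.
Theorem~\ref{Thm:Manifold} gives a triangulated example for $n = 4$.
Suppose that $N$ is a triangulated example of dimension $n$.
Let $R$ be the manifold given by Theorem~\ref{Thm:Relative}.
By the facts recalled after that theorem, $R$ satisfies the hypotheses of Lemma~\ref{Lem:Double}.
Its double is a triangulated example of dimension $n + 1$.
\end{proof}

\subsection{Questions}

Our three-complex cannot be improved by collapsing further, since $\pi_1(W)$ contains closed hyperbolic three-manifold groups.

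\begin{question}
Is there a two-dimensional example in Theorem~\ref{Thm:Complex}?
Is there a non-positively curved example in Theorem~\ref{Thm:Manifold}?
\end{question}

Multiplication by $\tau^2$ preserves the arrangement.
It contracts one factor of $V$ and expands the other.

\begin{question}
Does the resulting group $K \rtimes \ZZ$ have a geometrically finite convergence action on a space obtained, as in~\cite{MSS}, by collapsing the leaves of both foliations?
\end{question}

\appendix

\section{Fillings, complexes, and fixed sets}
\label{App:Tools}

\subsection{Dehn filling}

We use Thurston's hyperbolic Dehn surgery theorem, together with the geometric convergence of the fillings.
See~\cite[Chapter~5]{Thurston}, and see~\cite{DM} for orbifolds.

\begin{theorem}
\label{Thm:Filling}
Suppose that $X$ is the complement of a hyperbolic link in $S^3$.
Let $X_0$ be the complement of an open tubular neighbourhood of the link, with a fixed riemannian metric.
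Let $Q_k$ be the orbifold with cone angle $2\pi/k$ along the link.
Then, for all large $k$, there is a hyperbolic metric on $Q_k$ as follows.
\begin{enumerate}
\item The tubular neighbourhood is a union of round tubes about the singular geodesics. Their radii tend to infinity with $k$.
\item On $X_0$ the metric is bilipschitz to the fixed one, with constant independent of $k$.
\end{enumerate}
Also, each non-trivial element of $\pi_1(X)$ has non-trivial image in $\pi_1(Q_k)$ for all but finitely many $k$. \qed
\end{theorem}

\subsection{Simplicial maps}

The first statement below comes from the join structure of simplices.
The second follows from it by~\cite[Theorem~6]{McCord}.

\begin{theorem}
\label{Thm:Simplicial}
Suppose that $f$ is a simplicial map of simplicial complexes.
The preimage of the open star of a simplex is homotopy equivalent to the preimage of any interior point of that simplex.
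Suppose that $U$ is a union of open stars, and that every point of $U$ has contractible preimage.
Then $f^{-1}(U) \to U$ is a homotopy equivalence. \qed
\end{theorem}

\subsection{CAT(0) complexes}

The following statements are, in order, the link condition~\cite[Chapter~II.5]{BH}, Bridson's semisimplicity theorem~\cite{Bridson}, and the flat torus theorem~\cite[Theorem~II.7.1]{BH}.
None requires local finiteness.

\begin{theorem}
\label{Thm:CAT0}
Suppose that $Y$ is a simply connected, piecewise euclidean two-complex with finitely many shapes.
Suppose that every circuit in the link of every vertex has length at least $2\pi$.
\begin{enumerate}
\item The complex $Y$ is a complete CAT(0) space.
\item Every cellular isometry of $Y$ attains its translation length.
\item If $\ZZ^2$ acts freely by cellular isometries, then it preserves a flat, and acts on that flat as a lattice of translations. \qed
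\end{enumerate}
\end{theorem}

\subsection{Fixed sets}

For the following theorem of Smith, see~\cite[Section~VII.10]{Brown}.

\begin{theorem}
\label{Thm:Smith}
Suppose that a group of prime order $k$ acts simplicially on a contractible, finite-dimensional complex.
Then its fixed set has the mod $k$ homology of a point.
In particular, the fixed set is connected. \qed
\end{theorem}

\subsection{Relative hyperbolisation}

The next statement is needed only for Corollary~\ref{Cor:Dimensions}.
It is the result of applying relative strict hyperbolisation~\cite{DJW, Belegradek} to $N \times [0,1]$.

\begin{theorem}
\label{Thm:Relative}
Suppose that $N$ is a closed, connected, aspherical, triangulated manifold.
Then there is a compact, connected, aspherical, triangulated manifold $R$ whose boundary is two $\pi_1$--injective copies of $N$.
Furthermore, $\pi_1(R)$ is hyperbolic relative to the two boundary subgroups. \qed
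\end{theorem}

In a finitely generated, torsion-free, relatively hyperbolic group, the peripheral subgroups are undistorted and form a malnormal family.
Also, every Baumslag--Solitar subgroup is conjugate into one of them.
See~\cite{Osin}.

\end{document}
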